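\documentclass[11pt, reqno]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\loc}{\mathrm{loc}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title{Large data dynamics and blowup profiles in energy supercritical Yang--Mills theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equivariant Yang--Mills equation in $1+d$ dimensions, $d\geq5$, for data of arbitrary size.
For $d=5$ we prove that a singularity is asymptotically self--similar as soon as the field has a limit along the incoming light ray that ends at the singularity. If the field stays between the vacuum and the top of the potential barrier inside the backward lightcone, the profile is Bizo\'n's ground state $W_0$.
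For all $d\geq 5$ we prove that every weak solution with smooth decaying data becomes smooth in a forward lightcone and scatters. Consequently, all topologically nontrivial solutions with such data blow up in finite time. For $d=5$ their lifespan is at most a constant times the energy.
\end{abstract}

\maketitle

\section{Introduction}

The $SO(d)$--equivariant Yang--Mills equations on $\R^{1+d}$ reduce to
\begin{equation}\label{eq:main}
\psi_{tt}-\psi_{rr}-\frac{d-3}{r}\psi_r+\frac{V'(\psi)}{r^2}=0,\qquad V(\psi)=\frac{d-2}{4}\psi^2(\psi+2)^2,
\end{equation}
with the energy
\[ E(t)=\int_0^\infty\left[\tfrac12\psi_t^2+\tfrac12\psi_r^2+\tfrac{1}{r^2}V(\psi)\right]r^{d-3}dr. \]
The two vacua $\psi=0$ and $\psi=-2$ are exchanged by the reflection $\psi\mapsto-2-\psi$, and the barrier between them has its top at $\psi=-1$. Stretching a solution by a factor $\lambda$ multiplies its energy by $\lambda^{d-4}$. We consider the supercritical range $d\geq5$.

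In this range singularities form from smooth data \cite{CST98}. For $d=5$ there are infinitely many smooth self--similar solutions $\psi=W(\frac{r}{T-t})-1$, see \cite{B02}, and the simplest profile is
\[ W_0(\rho)=\frac{1-\rho^2}{1+\frac35\rho^2}. \]
Numerical experiments \cite{BT01}, \cite{B02}, \cite{BB15} suggest that every solution either disperses or blows up in finite time, and that generic blowup is governed by $W_0$ or its analogue in higher dimensions.

The rigorous results on this picture are perturbative. Donninger \cite{D14} proved that $W_0$ is nonlinearly stable if it is mode stable, and mode stability was established in \cite{CDGH16}. This has been extended to all $d\geq 5$ and beyond the lightcone \cite{G22}, \cite{G23}, \cite{DO21}, \cite{DO24}. For related supercritical equations, large solutions are known to scatter if a critical Sobolev norm is assumed to stay bounded \cite{KM11}, \cite{DKM14}, \cite{DL15}. No such bound is available for Eq.~\eqref{eq:main}. Even $\psi$ itself is not known to be bounded, and the defocusing sign of the cubic term is no guarantee, cf.~\cite{CIP26}, \cite{SWZ26}.

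We obtain the following description of large solutions.

\begin{theorem}[main results, qualitative version]
Let $d\geq5$. A solution of Eq.~\eqref{eq:main} with smooth decaying data either blows up in finite time or scatters. It always blows up if it connects the two vacua. For $d=5$ the blowup is asymptotically self--similar whenever $\psi$ has a limit along the boundary of the backward lightcone, and the profile is $W_0$ whenever $-1\leq\psi\leq0$ inside that cone.
\end{theorem}

\subsection{Smooth and weak solutions}
We prescribe data $(\psi,\psi_t)|_{t=0}=(f,g)$ of finite energy $E$. Then $\psi_\infty:=\lim_{r\to\infty}f(r)$ exists and belongs to $\{0,-2\}$.

A solution is \emph{smooth} if $r^{-2}\psi$ is a smooth function of $(t,x)$, $r=|x|$. In particular, $\psi(t,0)=0$. We call it \emph{topologically nontrivial} if $\psi_\infty=-2$. Smooth data have a unique smooth evolution on a maximal interval $[0,T)$. Away from the center Eq.~\eqref{eq:main} is a one--dimensional wave equation with positive energy, so if $T<\infty$ the only singular point at time $T$ is $(T,0)$.

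\begin{definition}
A \emph{weak solution} is a function
\[ \psi\in C([0,\infty),H^1_\loc(0,\infty))\cap C^1([0,\infty),L^2_\loc(0,\infty)) \]
which solves Eq.~\eqref{eq:main} in the sense of distributions in $r>0$ and satisfies $E(t)\leq E(s)<\infty$ for $s=0$ and almost every $s>0$, and all $t\geq s$. A time $t_0>0$ is \emph{regular} if $r^{-2}(\psi-\psi_\infty)$ is smooth near $(t_0,0)$. We denote by $\Sigma\subset[0,\infty)$ the closed set of all other times.
\end{definition}

Thus $\Sigma$ contains the singular times, and also the times at which the center sits in the wrong vacuum. We call the data \emph{admissible} if they have finite energy, are smooth for $r>0$, and $r^{\frac{d-3}{2}}f'$ and $r^{\frac{d-3}{2}}g$ belong to $H^k(1,\infty)$ for all $k$.

\subsection{The main results}
The first theorem describes singularities without assuming closeness to any profile.

\begin{theorem}[blowup profiles]\label{thm:profile}
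Let $d=5$ and let $\psi$ be a smooth finite energy solution which blows up at $T<\infty$. Set $\psi^\lambda(t,r):=\psi(T+\lambda t,\lambda r)$.
\begin{enumerate}
\item[(a)] Suppose that $\psi(t,T-t)$ has a finite limit as $t\to T-$. Then this limit is $-1$ and, as $\lambda\to0+$, one of the following holds.
\begin{enumerate}
\item[(i)] There is a smooth self--similar profile $W$ with $W(0)=1$, $W(1)=0$ such that $\psi^\lambda\to W(\frac{r}{-t})-1$ in $C^\infty_\loc(\{t<0,\,r\geq0\})$.
\item[(ii)] $\psi^\lambda\to-1$ locally uniformly in $\{t<0,\,r>0\}$.
\end{enumerate}
\item[(b)] Suppose that $-1\leq\psi(t,r)\leq0$ for $r\leq T-t$ and all $t$ close to $T$. Then \emph{(i)} holds with $W=W_0$.
\end{enumerate}
\end{theorem}

The second theorem makes assumptions on the data only.

\begin{theorem}[global dynamics]\label{thm:global}
Let $d\geq5$. All finite energy data have a weak evolution, and every weak solution $\psi$ has the following properties, with $C=C(d)$.
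\begin{enumerate}
\item[(a)] If $d=5$ and the data are smooth for $r>0$, then $\Sigma$ has Lebesgue measure at most $CE$.
\item[(b)] If the data are admissible, there is a $T_*<\infty$, depending only on the data, such that $\Sigma\subset[0,T_*]$ and $\psi$ is smooth in $t-r>T_*$. Moreover, there is a finite energy solution $\varphi$ of $\varphi_{tt}-\varphi_{rr}-\frac{d-3}{r}\varphi_r+\frac{2(d-2)}{r^2}\varphi=0$ such that
\[ \|\psi(t,\cdot)-\psi_\infty\|_{L^\infty}+\int_0^\infty\left[(\psi_t-\varphi_t)^2+(\psi_r-\varphi_r)^2\right]r^{d-3}dr\to0\quad\mbox{as }t\to\infty. \]
\item[(c)] If in addition $(f,g)=(\psi_\infty,0)$ for $r\geq R$, one may take $T_*=C(R+E^{\frac{1}{d-4}})$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Let $d\geq 5$.
\begin{enumerate}
\item[(a)] A smooth solution with admissible data either blows up at a time $T\leq T_*$, or it is global and scatters. If it is topologically nontrivial, it blows up.
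\item[(b)] For $d=5$ every smooth, topologically nontrivial finite energy solution has $T\leq CE$.
\item[(c)] Among smooth data supported in a fixed ball, those which lead to blowup form a closed set in the $C^\infty$ topology.
\end{enumerate}
\end{corollary}

Remarks:
\begin{itemize}
\item By Theorem \ref{thm:profile}(b), a pointwise condition on $\psi$ alone forces the solution into the neighborhood of $W_0$ where \cite{D14} and \cite{CDGH16} apply. Every such singularity is therefore stable.
\item Corollary \ref{cor:main}(c) shows that solutions at the threshold of dispersion are themselves singular in finite time, as observed numerically in \cite{BT01}.
\item Corollary \ref{cor:main}(a) is false for $d=4$, where the instanton is static and topologically nontrivial. The power of $E$ in part (b) is the only one compatible with scaling.
\item We do not prove that $W_0$ is generic. The hypotheses of Theorem \ref{thm:profile} concern the solution, and we do not derive them from the data. We do not know whether $\psi$ can oscillate forever along the lightcone, or whether alternative (ii) occurs.
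\end{itemize}

\subsection{An outline of the proof}
\begin{enumerate}
\item A singularity at the center emits only outgoing waves. Hence the incoming part of a weak solution stays smooth.
\item The Morawetz estimate \cite{M68} has an error of the wrong sign where $\psi$ is far from the vacuum. To remove it we average in time, obtain a stationary measure on eternal solutions, and show by a Rellich--type theorem, cf.~\cite{K59}, that these solutions are static. This replaces the channel of energy argument of \cite{DKM14} and needs no critical norm.
\item Together, these facts give an $\varepsilon$--regularity theorem. We prove it by compactness and iteration, as in Lin's proof \cite{L98} of the theorem of Caffarelli, Kohn and Nirenberg.
\item By supercriticality, the rescaled energy is small at large scales. As in Leray's work on the Navier--Stokes equations \cite{L34}, this yields eventual regularity.
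\item For Theorem \ref{thm:profile} we solve the equation from the lightcone towards the center. In this direction it is focusing. Large values near the cone would therefore create a singularity at some $r>0$, which is impossible. This gives the missing a priori bounds, and a uniqueness argument on the cone shows that all blowup limits are self--similar.
\end{enumerate}

\subsection{Notation}
We set
\[ m=\tfrac{d-3}{2},\qquad \kappa=m-\tfrac12=\tfrac{d-4}{2},\qquad \ell=m+1,\qquad K=d+4, \]
and use the null coordinates $u=t-r$, $v=t+r$. Lines $v=\mathrm{const}$ are \emph{incoming rays} and lines $u=\mathrm{const}$ are \emph{outgoing rays}. Constants implicit in $\lesssim$ depend only on $d$ unless stated otherwise.

\section{Transformation to a one--dimensional wave equation}

\subsection{Formulation in null coordinates}
Let $U:=r^m\psi$ and
\[ P(\psi):=V(\psi)+\tfrac12m(m-1)\psi^2\geq 0,\qquad \mc P(r,U):=r^{2m-2}P(r^{-m}U),\qquad N:=\partial_U\mc P. \]
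Then $P''(0)=\ell(\ell+1)$ and Eq.~\eqref{eq:main} becomes
\begin{equation}\label{eq:U}
U_{tt}-U_{rr}=4U_{uv}=-N(r,U).
\end{equation}
The function $\Phi:=r^{-2}\psi=r^{-\ell-1}U$, viewed as a radial function on $\R^{1+(d+2)}$, satisfies
\begin{equation}\label{eq:Phi}
\Box\Phi:=\Phi_{tt}-\Delta\Phi=-(d-2)(3\Phi^2+|x|^2\Phi^3).
\end{equation}

Integration of Eq.~\eqref{eq:U} along an incoming ray gives
\begin{equation}\label{eq:transport}
\partial_v^{k+1}U(u_2,v)=\partial_v^{k+1}U(u_1,v)-\tfrac14\int_{u_1}^{u_2}\partial_v^k[N(r,U)]\,du,
\end{equation}
and the integrand involves only $\partial_v^jU$ with $j\leq k$. By induction on $k$, smoothness in $v$ and bounds on $v$--derivatives propagate along incoming rays, on any compact subset of $r>0$ where $U$ is bounded. The same holds for $u$--derivatives along outgoing rays. A solution that is smooth in each of $u$ and $v$ is smooth.

\subsection{Local energy}
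We set
\[ E(t;R):=\int_0^R\left[\tfrac12U_t^2+\tfrac12U_r^2+\mc P(r,U)\right]dr. \]
This equals the part of $E(t)$ in $r<R$ plus $\frac m2R^{2m-1}\psi(t,R)^2$. By Hardy's inequality $U(t,0)=0$, and $E(t;\infty)=E(t)$ if $\psi_\infty=0$. Consequently,
\begin{equation}\label{eq:pointwise}
|\psi(t,r)|\leq\sqrt2\,r^{-\kappa}E(t;r)^{1/2}.
\end{equation}
In $r>0$ weak solutions satisfy the exact energy identity. We subtract this identity, for the exterior of an outgoing cone, from the energy inequality. For almost every $s$, all $t\geq s$ and all $\rho>0$ this gives
\begin{equation}\label{eq:cone}
E(t;\rho+t-s)\leq E(s;\rho)+\int_s^t(2U_v^2+\mc P)(t',\rho+t'-s)\,dt'.
\end{equation}

Let $Q_R:=\{|t|\leq R,\ 0<r\leq R\}$. By a \emph{weak solution on $Q_R$} we mean the restriction of a time translate of a weak solution. We use the scale invariant quantity
\[ \fe(R):=R^{-\kappa}\sup_{|t|\leq R}E(t;R)^{1/2}. \]
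A subscript, as in $\fe_{t_0}(R)$, means that the center is moved to $(t_0,0)$. For $0<\rho<R\leq\frac1{40}$, averaging \eqref{eq:cone} over $s\in[-3R,-2R]$ yields
\begin{equation}\label{eq:star}
R^{2\kappa}\fe(R)^2\leq\frac1R\int_{-1}^1E(t;\rho)\,dt+\sup_{-3R\leq s\leq-2R}\int_s^R(2U_v^2+\mc P)(t,\rho+t-s)\,dt.
\end{equation}
The segments in the last term lie in $\{u\leq-2R,\ r\geq\rho,\ |t|+r\leq8R\}$.

\begin{lemma}\label{lem:Morawetz}
There is a $c_0\in(0,1)$ such that every weak solution satisfies
\begin{align*}
\int_I\Big[E(t;\rho)+\int_\rho^{L/2}\frac\rho r\mc P\,dr\Big]dt\lesssim{}&\rho\Big(1+\frac{|I|}{L}\Big)\sup_{t\in I}E(t;L)\\
&+\int_I\int_0^L\min\{1,\tfrac\rho r\}\,r^{2m-2}1_{\{|\psi|\geq c_0\}}\,dr\,dt
\end{align*}
for all bounded intervals $I$ and $0<2\rho\leq L\leq\infty$. For the equation linearized at $U=0$ the same holds without the last term.
\end{lemma}

\begin{proof}
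It suffices to treat $L<\infty$. Let $a(r)=\min\{r,\rho,2\rho(1-\frac rL)\}$. Multiplication of Eq.~\eqref{eq:U} by $aU_r$ gives
\[ -\frac{d}{dt}\int_0^LaU_tU_r\,dr=\int_0^L\left[a'\left(\tfrac12U_t^2+\tfrac12U_r^2-\mc P\right)+\tfrac ar\,r^{2m-2}D(\psi)\right]dr, \]
where $D:=m\psi P'-(2m-2)P$. There is no boundary term at $r=0$, because $a(r)=r$ there and the energy density is integrable.

The ratio $D/P$ tends to $2$ as $\psi\to0$ and to $2m+2$ as $|\psi|\to\infty$. Hence $D\geq\frac32P-C1_{\{|\psi|\geq c_0\}}$ for a suitable $c_0$. Since $a'=1$ on $(0,\rho)$, $a'=0$ on $(\rho,\frac L2)$ and $|a'|=2\rho/L$ on $(\frac L2,L)$, the claim follows by integration over $I$.
\end{proof}

\subsection{Existence of weak solutions}

\begin{proposition}\label{prop:exist}
All finite energy data have a weak evolution. Every smooth finite energy solution on $[0,T)$ is the restriction of a weak solution.
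\end{proposition}

\begin{proof}
By reflection we may assume $\psi_\infty=0$. For $\eta>0$ we solve Eq.~\eqref{eq:U} in $r>\eta$ with a Dirichlet condition and the data shifted to the right by $\eta$. The nonlinearity is Lipschitz on bounded sets from $\dot H^1_0(\eta,\infty)$ to $L^2$, so the solution $U_\eta$ is global. Its energy is conserved and tends to $E$ as $\eta\to0$, by dominated convergence.

Along a subsequence, $U_\eta$ converges locally uniformly to a solution $U$ with the given data and $E(t)\leq E$. It has the required continuity by d'Alembert's formula. By \eqref{eq:transport}, $\partial_vU_\eta\to U_v$ \emph{strongly} in $L^2_\loc$. Lemma \ref{lem:Morawetz} applies to $U_\eta$, since the boundary term $\frac12a(\eta)(\partial_rU_\eta)^2$ has the favorable sign. With \eqref{eq:pointwise} it shows that $\int_IE_\eta(t;\rho)dt\to0$ as $\rho\to0$, uniformly in $\eta$.

Let $0\leq\zeta\in C_c^\infty(0,\infty)$ be a function of $t$, and let $\chi(r)$ decrease from $1$ to $0$ on $[\frac\rho2,\rho]$. Denote the energy densities by $e$ and $e_\eta$. Then
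\begin{align*}
-\iint\zeta'(1-\chi)e&=\iint\zeta|\chi'|(U_u^2-U_v^2)\\
&\leq\liminf_{\eta\to0}\iint\zeta|\chi'|\left[(\partial_uU_\eta)^2-(\partial_vU_\eta)^2\right]=\liminf_{\eta\to0}\iint\zeta'\chi e_\eta.
\end{align*}
Letting $\rho\to0$ we find $E'\leq0$ in distributions. Since $E(t)$ is lower semicontinuous, the energy inequality follows.

A smooth solution with $T<\infty$ is smooth up to $t=T$ in $r>0$, and $E(T)\leq E$. We continue it from time $T$ by the first part.
\end{proof}

\section{Absence of trapped energy}

In this section we show that the last term in Lemma \ref{lem:Morawetz} is negligible for solutions of small energy. Such solutions need not be small near $r=0$.

\subsection{A Rellich--type lemma}

\begin{lemma}\label{lem:Rellich}
Let $A$ be an injective self--adjoint operator on a separable Hilbert space $\mc H$ and let $r_1>0$. Let $Y,Z:[r_1,\infty)\to\mc H$ be continuous, with $Y$ bounded and square integrable. If
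\[ Y''+\Big(A^2-\frac{\ell(\ell+1)}{r^2}\Big)Y=Z \]
in the weak sense and $\|Z(r)\|\leq Mr^{-5/2}\|Y(r)\|$ for some $M$, then $Y=0$.
\end{lemma}

\begin{proof}
We rescale to $r_1=1$ and let constants depend on $Y$ and $M$. By the spectral theorem we may assume that $\mc H$ is an $L^2$ space and that $A$ is multiplication by a function $\omega\neq0$. At almost every point of the measure space we obtain a scalar equation
\[ y''+(\omega^2-\ell(\ell+1)r^{-2})y=z,\qquad y\in L^2(1,\infty),\quad z\in L^1(1,\infty). \]
The homogeneous equation has the solutions $H$ and $\overline H$, where $H(r)=\sqrt{|\omega|r}\,H^{(1)}_{\ell+1/2}(|\omega|r)$ satisfies $|H(r)|\simeq1+(|\omega|r)^{-\ell}$. All its nonzero solutions oscillate at infinity with nonvanishing amplitude. Hence
\begin{equation}\label{eq:Green}
y(r)=\int_r^\infty\mc G_\omega(r,s)z(s)\,ds,
\end{equation}
where
\[ \mc G_\omega(r,s)=\frac{\sin\omega(s-r)}{\omega}+\int_r^s\frac{\sin\omega(\sigma-r)}{\omega}\,\frac{\ell(\ell+1)}{\sigma^2}\,\mc G_\omega(\sigma,s)\,d\sigma. \]
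Comparison of Volterra series gives $|\mc G_\omega|\leq\mc G_0\leq s^{\ell+1}r^{-\ell}$.

If $|\omega|r\geq1$, then $|\mc G_\omega(r,s)|\lesssim|\omega|^{-1}|H(r)H(s)|\lesssim r$. If $|\omega|r\leq1$, we integrate the identity $(y/H)'=-H^{-2}\int_r^\infty Hz$ from $1$ to $r$. In both cases,
\[ |y(r)|\lesssim r^{-\ell}|y(1)|+\int_1^r\Big(\frac\sigma r\Big)^\ell\int_\sigma^\infty|z(s)|\,ds\,d\sigma+r\int_r^\infty|z(s)|\,ds \]
uniformly in $\omega$. By Minkowski's inequality the same holds for $\|Y\|$ and $\|Z\|$. Thus $\|Z\|\lesssim r^{-2-a}$ with $0<a<\ell$ implies $\|Y\|\lesssim r^{-a}$. Starting from $\|Y\|\lesssim1$, finitely many steps give $\|Y\|\lesssim r^{-\ell+1/4}$.

Now \eqref{eq:Green} yields
\[ r^\ell\|Y(r)\|\lesssim\int_r^\infty s^{-3/2}\,s^\ell\|Y(s)\|\,ds<\infty, \]
and Gronwall's inequality shows $Y=0$.
\end{proof}

\subsection{Stationary measures}

\begin{lemma}\label{lem:static}
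A static solution with $U_r\in L^2(0,\infty)$ and $U(0)=0$ vanishes.
\end{lemma}

\begin{proof}
In the variable $s=\log r$ we have $\psi''+2\kappa\psi'=V'(\psi)$. Furthermore, $\psi\to0$ as $s\to\infty$, and $\int e^{2\kappa s}\psi'^2ds<\infty$ by Hardy's inequality. The function $H=\frac12\psi'^2-V(\psi)$ satisfies $H'=-2\kappa\psi'^2$ and tends to $0$ at $+\infty$. Hence $H\geq0$ and $H'\leq-4\kappa H$. If $H$ were positive somewhere, then $\psi'^2\geq2H\geq ce^{-4\kappa s}$ as $s\to-\infty$, which contradicts the integrability. So $H=0$, $\psi'=0$ and $\psi=0$.
\end{proof}

\begin{proposition}\label{prop:notrap}
Let $U_j$ be weak solutions on $Q_1$ with $\fe_j(1)\leq\varepsilon_j\to0$. Then, for all $\rho\in(0,\frac12]$,
\[ \limsup_{j\to\infty}\varepsilon_j^{-2}\int_{-1}^1E_j(t;\rho)\,dt\lesssim\rho. \]
\end{proposition}

\begin{proof}
We stretch $\psi_j$ by the factor $T_j=\varepsilon_j^{-1/\kappa}$. This gives solutions $\tilde U_j$ on $Q_{T_j}$ with energy at most $1$. By Lemma \ref{lem:Morawetz} and \eqref{eq:pointwise} it suffices to show, for fixed $r_0$, that
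\begin{equation}\label{eq:average}
\frac{1}{2T_j}\int_{-T_j}^{T_j}\int_0^{r_0}r^{2m-2}\min\{1,|\tilde\psi_j|\}\,dr\,dt\to0.
\end{equation}

We extend $\tilde U_j$ to $\R\times(0,\infty)$ by composing it with the nearest point projection onto $Q_{T_j}$. The extensions are bounded by $\sqrt{2r}$ and uniformly H\"older continuous of order $\frac12$. Hence all their time translates lie in one translation invariant compact set $\mc K\subset C(\R\times(0,\infty))$. Let $\mu_j$ be the law of $\tilde U_j(s+\cdot,\cdot)$, with $s$ uniformly distributed in $[-T_j,T_j]$. Any weak limit $\mu$ of these measures is invariant under time translations. It is supported on solutions of Eq.~\eqref{eq:U} in $\R\times(0,\infty)$ which satisfy $\int(U_t^2+U_r^2)dr\leq2$ for almost all $t$. We claim that $\mu=\delta_0$. This implies \eqref{eq:average}, because the inner integral at $t=0$ is a continuous function on $\mc K$.

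Time translations act on $L^2(\mu)$ as a strongly continuous unitary group $e^{itA}$. For fixed $h\in\R$ we define $Y(r)\in L^2(\mu)$ to be the function $U\mapsto U(h,r)-U(0,r)$. It lies in the range of $e^{ihA}-1$ and is thus orthogonal to $\ker A$. It is bounded in $r$ by H\"older continuity, and $\int\|Y\|^2dr\leq2h^2$.

Fix $r_1>0$. For $r\geq r_1$ and $|U|\leq\sqrt{2r}$ we have
\[ |\partial_UN-\ell(\ell+1)r^{-2}|=r^{-2}|P''(\psi)-P''(0)|\leq M(r_1)r^{-5/2}, \]
because $\kappa\geq\frac12$. So Eq.~\eqref{eq:U} shows that $Y$ satisfies the hypotheses of Lemma \ref{lem:Rellich} on $\mc H=(\ker A)^\perp$. Hence $Y=0$ for all $h$ and all $r>0$. This means that $\mu$--almost every $U$ is static, and Lemma \ref{lem:static} gives $\mu=\delta_0$.
\end{proof}

\section{Regularity at the center}

\subsection{Incoming waves}
We measure incoming waves on the outgoing segments
\[ S_R:=\{u=-R,\ |v|\leq\tfrac R2\}\subset Q_R, \]
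on which $r\simeq R$. We set
\[ \mathfrak a(R):=R^{-m}\|U\|_{L^\infty(S_R)},\qquad \fn(R):=\sum_{k=0}^{K+1}R^{k-m}\|\partial_v^kU\|_{L^\infty(S_R)}. \]
By \eqref{eq:pointwise}, weak solutions satisfy $\mathfrak a(R)\lesssim\fe(R)$.

\begin{lemma}\label{lem:incoming}
Let $U$ be a continuous solution of Eq.~\eqref{eq:U} on $\bigcup_{R\leq s\leq1}S_s$ with $|\psi|\leq1$ and $U|_{S_1}\in C^{K+1}$. Then
\[ \fn(R)\lesssim R^3\fn(1)+\mathfrak a(R)+\int_R^1\Big(\frac Rs\Big)^3\mathfrak a(s)\frac{ds}{s}. \]
\end{lemma}

\begin{proof}
Let $y(s)=\|\partial_v^{K+1}U\|_{L^\infty(S_s)}$. The Moser estimate and interpolation on $S_s$ give
\[ \|\partial_v^K[N(r,U)]\|_{L^\infty(S_s)}\leq s^{-1}y(s)+Cs^{m-K-2}\mathfrak a(s). \]
By \eqref{eq:transport} and Gronwall's inequality, $Ry(R)\leq y(1)+C\int_R^1s^{m-K-1}\mathfrak a(s)ds$. We multiply by $R^{K-m}$ and use $K-m\geq3$. The lower derivatives are estimated by interpolation.
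\end{proof}

\begin{lemma}\label{lem:propagation}
Let $\Delta=\{|t|+|x|<b\}\subset\R^{1+(d+2)}$, let $s\geq1$, and let $k\geq s$ be an integer. Suppose that $\Phi\in L^2_\loc(\Delta)$ is radial, $\Box\Phi\in H^{s-1}_\loc(\Delta)$ and $\partial_v^k\Phi\in L^2_\loc(\Delta\setminus\{x=0\})$. Then $\Phi\in H^s_\loc(\Delta)$. A family that is bounded in the three spaces of the hypothesis is bounded in $H^s_\loc(\Delta)$.
\end{lemma}

\begin{proof}
We use the theorem on propagation of singularities \cite[Theorem 26.1.4]{H85}: if $\Box\Phi\in H^{s-1}_\loc$, the $H^s$ wave front set of $\Phi$ is a union of maximal null bicharacteristics.

Rotations annihilate $\Phi$, so each of these bicharacteristics lies over a light ray that meets $x=0$. By the shape of $\Delta$ it does so inside $\Delta$, and it is incoming just before. But $\partial_v$ is elliptic at the covectors of an incoming ray, so $\Phi$ is microlocally in $H^k$ there. Hence the wave front set is empty. The last statement follows from the closed graph theorem.
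\end{proof}

\subsection{Decay of the local energy}

\begin{lemma}\label{lem:step}
There is a $C_1$ such that for every $\theta\in(0,1)$ one can find a $\delta>0$ with the following property. Let $U$ be a weak solution on $Q_1$, let $0<\varepsilon\leq\delta$, and suppose that for some function $G$,
\[ \fe(1)\leq\varepsilon,\qquad\|G\|_{C^K(S_1)}\leq\varepsilon,\qquad\|U_v-G\|_{L^2(S_1)}\leq\delta\varepsilon. \]
Then $\fe(R)\leq C_1R^2\varepsilon$ for $\theta\leq R\leq1$.
\end{lemma}

\begin{proof}
The function $R^\kappa\fe(R)$ is nondecreasing. It therefore suffices to take sequences $U_j,G_j,\varepsilon_j$ which satisfy the hypotheses with $\delta_j\to0$, and to prove $\limsup_j\varepsilon_j^{-1}\fe_j(R)\lesssim R^2$ for each fixed $R\leq\frac1{40}$.

Along a subsequence, $U_j/\varepsilon_j\to U_\infty$ locally uniformly in $Q_1$, and $G_j/\varepsilon_j$ converges in $C^{K-1}$. The limit $U_\infty$ solves the linearized equation and has energy at most $1$. The incoming rays from $S_1$ cover $\Delta=\{|t|+r<\frac12\}$. By \eqref{eq:transport}, $\partial_vU_j/\varepsilon_j\to\partial_vU_\infty$ in $L^2$ on the outgoing segments in $\Delta\cap\{r\geq\rho\}$, uniformly in the segment. Also by \eqref{eq:transport}, the derivatives $\partial_v^kU_\infty$, $k\leq K$, obey universal local bounds in $\Delta\cap\{r>0\}$.

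The function $\Phi_\infty=r^{-\ell-1}U_\infty$ belongs to $H^1(\Delta)$. It solves $\Box\Phi_\infty=0$ also across the axis, which has capacity zero. Lemma \ref{lem:propagation} with $s=K$ and Sobolev embedding bound $\Phi_\infty$ in $C^1(\{|t|+r\leq\frac14\})$. Thus $|U_\infty|+r|\partial_vU_\infty|\lesssim r^{m+2}$ there. Now \eqref{eq:star} and Proposition \ref{prop:notrap} give
\[ \limsup_{j\to\infty}\varepsilon_j^{-2}R^{2\kappa}\fe_j(R)^2\lesssim\frac\rho R+\int_0^{8R}r^{2m+2}dr\lesssim\frac\rho R+R^{2\kappa+4}, \]
and we let $\rho\to0$.
\end{proof}

\begin{proposition}\label{prop:decay}
For every $\sigma\in(0,2)$ there are $\delta_\sigma,C_\sigma>0$ with the following property. Let $U$ be a weak solution on $Q_1$, let $G\in C^K(S_1)$, and set
\[ \alpha:=\fe(1)+\|G\|_{C^K(S_1)},\qquad\beta:=\sup_{0<h\leq1/2}h^{-\kappa}\|U_v-G\|_{L^2(S_1\cap\{|v|\leq h\})}. \]
If $\alpha+\beta\leq\delta_\sigma$, then $\fe(R)\leq C_\sigma(\alpha R^\sigma+\beta)$ for all $R\in(0,1]$. If $\beta=0$, then also $\fn(R)\leq C_\sigma\alpha R^\sigma$.
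\end{proposition}

\begin{proof}
We first split off the smooth part of the incoming wave. We modify $P'$ outside $[-1,1]$ so that it has compact support. On $\bigcup_{0<R\leq1}S_R$ let $U^\sharp$ solve the modified equation with the characteristic data $U^\sharp=U$ on $v=0$ and $U^\sharp_v=G$ on $S_1$. We mark the quantities belonging to $U^\sharp$ by $\sharp$. Note that $\fn^\sharp(1)\lesssim\alpha$.

Suppose that $|\psi|\leq1$ on $S_s$ for $R\leq s\leq1$. Let $y(s)$ be the $L^2$ norm of $\partial_v(U-U^\sharp)$ on $S_s\cap\{|v|\leq\frac R2\}$. On this set $|U-U^\sharp|\leq R^{1/2}y(s)$, and so \eqref{eq:transport} gives
\[ y(s)\leq y(1)+CR\int_s^1y(s')\frac{ds'}{s'^2}. \]
Gronwall's inequality implies
\begin{equation}\label{eq:sharp}
R^{-\kappa}\|\partial_v(U-U^\sharp)\|_{L^2(S_R)}+\|\psi-\psi^\sharp\|_{L^\infty(S_R)}\lesssim\beta.
\end{equation}

Let $R_j=\theta^j$ and $\varepsilon_j=\max\{C_0\alpha R_j^\sigma,\Lambda\beta\}$. We prove by induction that $\fe(R_j)+\fn^\sharp(R_j)\leq\varepsilon_j$ and that $|\psi|\leq1$ on $S_s$ for $s\geq R_j$. This holds for $j=0$ if $C_0$ is large and $\delta_\sigma$ is small.

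Assume it for some $j$. If $\Lambda$ is large and $\delta_\sigma$ is small, depending on $\theta$, then by \eqref{eq:sharp} we may apply Lemma \ref{lem:step} at scale $R_j$ with $U^\sharp_v$ in place of $G$. For $R_{j+1}\leq R\leq R_j$ we obtain $\fe(R)\leq C_1(R/R_j)^2\varepsilon_j$. In particular, $|\psi|\leq1$ on $S_R$, and \eqref{eq:sharp} gives $\mathfrak a^\sharp(R)\lesssim(R/R_j)^2\varepsilon_j+\beta$. Lemma \ref{lem:incoming}, applied to $U^\sharp$, now yields
\[ \fe(R)+\fn^\sharp(R)\leq C_2\left[(R/R_j)^2\varepsilon_j+\beta\right] \]
with $C_2$ independent of $\theta$. We fix $\theta$ such that $C_2\theta^2\leq\frac12\theta^\sigma$ and require $\Lambda\geq2C_2$. This closes the induction and proves the bound on $\fe$. If $\beta=0$, then $U=U^\sharp$ by \eqref{eq:sharp}.
\end{proof}

\begin{corollary}[$\varepsilon$--regularity]\label{cor:eps}
There is an $\varepsilon_*>0$ such that the following holds for every weak solution on $Q_1$ whose restriction to $S_1$ is smooth.
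\begin{enumerate}
\item[(a)] If $\fe(1)+\fn(1)\leq\varepsilon_*$, then $\Phi$ is smooth in $\Delta=\{|t|+r<\frac18\}$. Bounds for $U|_{S_1}$ in $C^\infty$ imply bounds for $\Phi$ in $C^\infty_\loc(\Delta)$.
\item[(b)] If $\limsup_{R\to0}\fe(R)$ is sufficiently small, then $\Phi$ is smooth near the origin.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) For $|t_0|\leq\frac18$ we have $\fe_{t_0}(\frac12)+\fn_{t_0}(\frac12)\lesssim\varepsilon_*$ by \eqref{eq:pointwise} and \eqref{eq:transport}. Proposition \ref{prop:decay} with $\sigma=1$ and $\beta=0$ gives $\fe_{t_0}(R)+\fn_{t_0}(R)\lesssim R$. At a sufficiently small scale we may therefore apply it again with any $\sigma<2$. Hence $|\psi|\leq C_\sigma' r^\sigma$ in $\Delta$, and $\Phi\in H^1(\Delta)\cap L^q(\Delta)$ for all $q<\infty$. In particular, Eq.~\eqref{eq:Phi} holds across the axis.

Suppose that $\Phi\in H^s_\loc(\Delta)$ with $s\geq1$. By interpolation, $\Phi$ has $s-\frac12$ derivatives in $L^p_\loc$ for some $p>2$. By the fractional Leibniz rule, the right--hand side of Eq.~\eqref{eq:Phi} then belongs to $H^{s-1/2}_\loc$. All $v$--derivatives of $\Phi$ are locally bounded in $r>0$ by \eqref{eq:transport}. So Lemma \ref{lem:propagation} gives $\Phi\in H^{s+1/2}_\loc(\Delta)$, with bounds, and we iterate.

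(b) Lemma \ref{lem:incoming} gives $\limsup\fn(R)\lesssim\limsup\fe(R)$. Hence (a) applies at a small scale.
\end{proof}

\section{Global dynamics}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Existence is Proposition \ref{prop:exist}. By reflection we assume $\psi_\infty=0$. Since the data are smooth for $r>0$, the function $U$ is smooth in $v$.

We apply Proposition \ref{prop:decay} with $\sigma=1$ at the point $(t_0,0)$ and at scale $t_0$. The initial segment is then $\{u=0,\ |v-t_0|\leq\frac{t_0}{2}\}$, where $U$ is determined by the data. Let $\Gamma(v)$ be the value of $U_v$ on $u=0$. In the original variables,
\[ \alpha\leq t_0^{-\kappa}E^{1/2}+\sum_{j=0}^Kt_0^{j+1-m}\|G^{(j)}\|_{L^\infty},\qquad\beta=\sup_{h\leq t_0/2}h^{-\kappa}\|\Gamma-G\|_{L^2(|v-t_0|\leq h)}. \]
If $\alpha+\beta$ is sufficiently small, then
\begin{equation}\label{eq:allscales}
\fe_{t_0}(R)\lesssim\alpha+\beta\quad\mbox{for all }R\leq t_0,
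\end{equation}
and $t_0$ is regular by Corollary \ref{cor:eps}(b).

(a) Let $d=5$, $t_0\geq E$ and $G=0$. Let $\Gamma_0$ be the value of $U_v$ on $t=0$, so that $\|\Gamma_0\|_{L^2}^2\leq E$. By \eqref{eq:pointwise} and \eqref{eq:transport}, $|\Gamma-\Gamma_0|\lesssim(E/t_0)^{1/2}$ on the segment. Hence
\[ (\alpha+\beta)^2\lesssim E/t_0+\mc M(\Gamma_0^2)(t_0), \]
where $\mc M$ is the Hardy--Littlewood maximal operator. The weak $(1,1)$ inequality gives $|\Sigma|\lesssim E$.

(b) Here constants may depend on the data. We claim that for all $k\geq1$,
\begin{equation}\label{eq:far}
\partial_v^kU\mbox{ is bounded in }r\geq\tfrac14\mbox{ and tends to $0$ as $r\to\infty$, uniformly in $t$}.
\end{equation}
Indeed, $N$ is a linear combination of the terms $r^{-2}U(r^{-m}U)^i$, $i=0,1,2$, and $|U|\lesssim r^{1/2}$. So any derivative of $N(r,U)$ is $O(r^{-3/2})$ as long as the derivatives of $U$ that occur in it are bounded. On $t=0$ all $r$--derivatives of $U_r$ and $U_t$ tend to zero by admissibility. The identity
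\[ \partial_v^{k+1}U=\partial_r\partial_v^kU-\tfrac14\partial_v^{k-1}[N(r,U)] \]
shows inductively that the same is true for $\partial_v^kU$. Now \eqref{eq:far} follows from \eqref{eq:transport} by induction on $k$, since $r^{-3/2}$ is integrable.

Let $q=\lceil m-1\rceil$ and let $G$ be the Taylor polynomial of $\Gamma$ at $t_0$ of degree $q-1$, with $G=0$ if $q=0$. Since $q-1<m-1$, \eqref{eq:far} gives $\alpha=o(1)$ as $t_0\to\infty$. For $|v-t_0|\leq h$ it gives $|\Gamma-G|\leq o(1)h^q$, and also $|\Gamma-G|\leq o(1)h^{q-1}$ if $q\geq1$. Thus $|\Gamma-G|\leq o(1)h^{m-1}$ and $\beta=o(1)$.

Consequently, all times beyond some $T_*$ are regular. Smoothness in $u$ propagates from the axis, so $\psi$ is smooth in $u>T_*$. Furthermore, \eqref{eq:allscales} and \eqref{eq:pointwise} show that $\|\psi(t,\cdot)\|_{L^\infty}\to0$.

It remains to prove scattering. We have $\fe_t(1)\to0$, and $\fn_t(1)\to0$ by \eqref{eq:far} and interpolation. Proposition \ref{prop:decay} and \eqref{eq:pointwise} thus give $|\psi|\lesssim\min\{r,r^{-\kappa}\}$ and $|\psi|<c_0$ for $t\geq t_1$, say. We divide the estimate of Lemma \ref{lem:Morawetz} by $\rho$ and let $\rho\to0$ to find
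\[ \int_{t_1}^\infty\int_0^\infty r^{-3}U^2\,dr\,dt<\infty. \]
The remainder $Z=N-\ell(\ell+1)r^{-2}U$ satisfies $|Z|\lesssim r^{-2}|\psi U|$. Let $\tilde U$ be any solution of the linearized equation with energy $1$. Then $\iint_{r\leq\rho}\tilde U_t^2\lesssim\rho$ by Lemma \ref{lem:Morawetz}. Summing over dyadic $\rho$ we obtain
\[ \int_t^\infty\!\!\int_0^\infty|Z\tilde U_t|\lesssim\sum_\rho\min\{\rho,\rho^{-\kappa}\}\Big(\int_t^\infty\!\!\int_0^\infty r^{-3}U^2\Big)^{1/2}\to0\quad\mbox{as }t\to\infty. \]
By duality, the Duhamel integral of $Z$ converges in the linear energy space. This is the asserted scattering.

(c) Let $t_0>2R$ and suppose that $\varepsilon:=t_0^{-\kappa}E^{1/2}$ is small. The incoming rays through the initial segment start where the data vanish, and $|\psi|\lesssim\varepsilon$ on them until they reach the segment. By \eqref{eq:transport}, $\fe_{t_0}(t_0)+\fn_{t_0}(t_0)\lesssim\varepsilon$. So $t_0$ is regular by Corollary \ref{cor:eps}(a).
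\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
We extend the solution by Proposition \ref{prop:exist}. If $T<\infty$, then $T\in\Sigma$. If $\psi_\infty=-2$, then $[0,T)\subset\Sigma$. Parts (a) and (b) thus follow from Theorem \ref{thm:global}. In (c), the time $T_*$ can be chosen locally uniformly in the data. Global existence is then equivalent to $T>T_*$, which is an open condition by continuous dependence.
\end{proof}

\section{The blowup profile in five dimensions}

Let $d=5$ and let $\psi$ be as in Theorem \ref{thm:profile}. We extend it to a weak solution and move the singularity to the origin. The extension is smooth in $u<0$. We set
\[ w=\psi+1,\qquad\tau=-\log|u|,\qquad x=\frac{v}{|u|}\in(-1,\infty),\qquad Y=(1+x)w. \]
The lightcone is $x=0$ and the center is $x=-1$. For $\tau\geq\tau_0$, Eq.~\eqref{eq:main} becomes the case $\mu=1$ of
\begin{equation}\label{eq:Y}
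(\partial_\tau+x\partial_x)Y_x=h_\mu(x,Y):=\frac{3\mu^2Y}{(1+\mu^2x)^2}-\frac{3Y^3}{(1+\mu^2x)^4}.
\end{equation}
For general $\mu>0$ this equation is solved by $\mu Y(\tau,\mu^2x)$. We denote the traces on the cone by $\gamma(\tau)=Y(\tau,0)$ and $b(\tau)=Y_x(\tau,0)$. They satisfy
\begin{equation}\label{eq:b}
b'=3\gamma(1-\gamma^2).
\end{equation}
In both parts of Theorem \ref{thm:profile} the function $\gamma$ is bounded, and we assume this from now on.

\subsection{Blowup limits}
Fix $\mu_0\in(0,1]$ such that $\mu_0|\gamma|\leq1$ and $\mu_0^5|Y_{xx}(\tau_0,\cdot)|\leq1$ on $[-\frac12,\frac12]$.

\begin{lemma}\label{lem:limit}
Let $\tau_j,L_j\to\infty$ and $\mu_j\in(0,\mu_0]$ with $\mu_j\to\mu\geq0$. Suppose that $\mu_j^3|b|\leq1$ on $[\tau_0,\tau_j+L_j]$ and that $\mu_j\gamma(\tau_j+\cdot)$ converges locally uniformly to a constant. Then a subsequence of
\[ Y_j(\tau,x):=\mu_jY(\tau_j+\tau,\mu_j^2x) \]
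converges, locally uniformly in $\R\times(-\mu^{-2},\infty)$, to a solution $Y_\infty(x)$ of $xY_\infty''=h_\mu(x,Y_\infty)$ which exists on all of $(-\mu^{-2},\infty)$. The limit is determined by $Y_\infty(0)$ and $Y_\infty'(0)=\lim\mu_j^3b(\tau_j)$, and $h_\mu(0,Y_\infty(0))=0$.
\end{lemma}

\begin{proof}
\emph{Step 1: compactness near the cone.}
Differentiation of \eqref{eq:Y} gives
\[ (\partial_\tau+x\partial_x+1)\partial_x^2Y_j=\partial_x[h_{\mu_j}(x,Y_j)]. \]
Backward characteristics stay in the strip $|x|\leq c$, where $c\leq\frac12$. As long as $\tau\leq L_j$ and $|\partial_x^2Y_j|\leq1/c$ in this strip, we have $|Y_j|,|\partial_xY_j|\leq2$. The right--hand side is then bounded by an absolute constant $C\geq1$, and hence $|\partial_x^2Y_j|\leq C$. For $c<1/C$ the bound therefore persists up to $\tau=L_j$.

So $\partial_xY_j$ is uniformly Lipschitz, and a subsequence of $(Y_j,\partial_xY_j)$ converges locally uniformly on $\R\times[-c,c]$. On $x=0$ the limit $Y_\infty$ is constant, and $\partial_xY_\infty$ is bounded with constant $\tau$--derivative $h_\mu(0,Y_\infty)$. Thus this derivative vanishes.

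\emph{Step 2: uniqueness.}
Let $Y^1,Y^2$ be solutions on $\R\times[-c,c]$ which obey these bounds and have the same values of $Y$ and $Y_x$ on $x=0$. Then $M:=\sup|Y^1_x-Y^2_x|/|x|$ is finite and $|Y^1-Y^2|\leq Mx^2$. Integration of \eqref{eq:Y} along characteristics from $\tau=-\infty$ gives $|Y^1_x-Y^2_x|\lesssim Mx^2$. Hence $M\lesssim cM$, and $M=0$ if $c$ is small. Applied to the translates of $Y_\infty$ in $\tau$, this shows that $Y_\infty$ is independent of $\tau$.

\emph{Step 3: continuation.}
Let $(x_-,x_+)$ be the maximal interval of existence of $Y_\infty$. For $x>0$ the cubic term in the ODE is restoring, so $x_+=\infty$. Any point with $x\in(x_-,\infty)$ is a corner of a null rectangle which has one side on the cone, has another side in the strip $|x|\leq c$, and is contained in $\{x>x_-\}$. By continuous dependence for the characteristic initial value problem, $Y_j\to Y_\infty$ locally uniformly on $\R\times(x_-,\infty)$.

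\emph{Step 4: the limit exists up to the center.}
Suppose that $x_->-\mu^{-2}$. Then $Y_\infty$ is unbounded near $x_-$. There $Y_\infty''$ is comparable to $Y_\infty^3$ whenever $|Y_\infty|$ is large. After a change of sign, it follows that $Y_\infty$ increases to $+\infty$ as $x\downarrow x_-$, with $|Y_\infty'|/Y_\infty\to\infty$.

We return to the null coordinates $u=-e^{-\tau}$, $v=xe^{-\tau}$ and set $Z_j=|u|Y_j$ for $j\leq\infty$. Then $\partial_u\partial_vZ_j=h_{\mu_j}/|u|$. Near the line $x=x_-$ the function $Z_\infty$ increases in $u$ and decreases in $v$. We fix a point with $u=-1$ and $x$ slightly larger than $x_-$. We take it as the origin of coordinates $\xi,\eta$, which are positive multiples of the increments of $u$ and $-v$, normalized so that the line is $\xi+\eta=1$.

On the square $[0,\frac9{10}]^2$ the equation reads
\[ Z_j(\xi,\eta)=F_j(\xi,\eta)+\int_0^\xi\!\!\int_0^\eta\mc N_j(\xi',\eta',Z_j)\,d\eta'd\xi',\qquad F_j:=Z_j(\xi,0)+Z_j(0,\eta)-Z_j(0,0), \]
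where for $j=\infty$ we require $\xi+\eta<1$. The function $F_\infty$ is positive and increasing in both variables, and $F_j\to F_\infty$ uniformly. If the base point is close enough to the line, there is a constant $k>0$ such that
\[ 0.9\,kZ^3\leq\mc N_j(\xi,\eta,Z)\leq1.1\,kZ^3\quad\mbox{for }Z\geq0.9\,Z_\infty(0,0)\mbox{ and all large }j\leq\infty. \]
Set $\underline Z(\xi,\eta):=0.9\,Z_\infty(0.8\,\xi,0.8\,\eta)$ for $\xi+\eta<\frac54$. Since $0.9\cdot0.8^2\cdot1.1<0.9^4$, we have
\[ \underline Z\leq0.9\,F_\infty+\int_0^\xi\!\!\int_0^\eta0.9\,k\underline Z^3. \]
For large $j$ we also have $F_j>0.9\,F_\infty$. Considering a point of contact with minimal $\xi+\eta$, we conclude that $Z_j>\underline Z$ wherever $\xi+\eta<\frac54$ in the square. But $\underline Z$ is unbounded there, whereas $Z_j$ is continuous on the closed square. This contradiction shows $x_-=-\mu^{-2}$.
\end{proof}

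\begin{lemma}\label{lem:b}
The function $b$ is bounded.
\end{lemma}

\begin{proof}
Otherwise we choose $\tau_j$ with $|b(\tau_j)|=\max_{[\tau_0,\tau_j]}|b|\to\infty$ and set $\mu_j^{-3}=2|b(\tau_j)|$. By \eqref{eq:b}, $b'$ is bounded, so Lemma \ref{lem:limit} applies with $\mu=0$. It yields a solution of $Y''=3Y^3/|x|$ on $(-\infty,0)$ with $Y(0)=0$ and $|Y'(0)|=\frac12$. Then $|Y|\geq\frac12|x|$ by convexity, and so $|Y|''\geq\frac32Y^2$. Such a function blows up at a finite value of $x$, a contradiction.
\end{proof}

\subsection{Self--similar profiles}
Solutions that are independent of $\tau$ have the form $w=W(\rho)$, $\rho=r/|t|$, for $t<0$, where
\begin{equation}\label{eq:ODE}
(1-\rho^2)(\rho^2W')'+3W(1-W^2)=0.
\end{equation}
Recall from \cite{B02}, \cite{BGW26} that the solutions which are regular at the center are $\pm W^a$, where $W^a=1-a\rho^2+\dots$ is analytic in $a$ and $\rho^2$. The Lyapunov function used below is also taken from these papers.

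\begin{lemma}\label{lem:ODE}
Let $W\in C^\infty(0,1]$ solve Eq.~\eqref{eq:ODE}. Then either $W$ is one of the constants $0,\pm1$, or $W(1)=0$ and $W=\pm W^a$ with $a$ in a countable subset of $(0,\infty)$. If $W$ is nonconstant and nonnegative, then $W=W_0$.
\end{lemma}

\begin{proof}
The equation at $\rho=1$ gives $W(1)\in\{0,\pm1\}$. The function
\[ H=\tfrac12\rho^2(1-\rho^2)W'^2-\tfrac34(1-W^2)^2 \]
satisfies $H'=-\rho W'^2$. If $H(\rho_1)>0$, then $\rho^2W'^2\geq2H(\rho_1)+\frac32(1-W^2)^2$ for $\rho<\rho_1$, and $W$ blows up at a positive $\rho$. Hence $H\leq0$. If $W(1)=\pm1$, it follows that $H=0$ and $W$ is constant.

Let $W(1)=0$ and $W\neq0$. Then $|W|<1$, $H(0+)>-\frac34$ and $\int_0^1\rho W'^2d\rho<\infty$. In the variable $\log\rho$ the first two derivatives of $W$ are bounded near $-\infty$. Therefore $\rho W'\to0$, and $W$ tends to an equilibrium other than $0$. The linearization at $\pm1$ has the exponents $2$ and $-3$, so the stable manifold theorem gives $W=\pm W^a$. Here $a>0$, since $|W|<1$.

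For every $a\geq0$ the solution $W^a$ has $H\leq0$ and thus $|W^a|\leq1$ on $[0,1)$. In the variable $X=1/\rho$, Eq.~\eqref{eq:ODE} reads $(X^2-1)W_{XX}=3W^3-3W$. On $[1,2]$ this is a Volterra equation with the bounded kernel $(X'-X)/(X'^2-1)$, $X\leq X'$. Hence $W^a(1)$ is analytic in $a\geq0$. It equals $1$ at $a=0$, so it has countably many zeros.

Finally, let $W\geq0$ be nonconstant. Then $W>0$ on $[0,1)$. Its zero at $\rho=1$ is simple, by Step 2 in the proof of Lemma \ref{lem:limit}. Following \cite{BO86}, we set $q=W'/W-W_0'/W_0$ and compute
\[ \left[\rho^2q\,(W^2-W_0^2)\right]'=\rho^2q^2(W^2+W_0^2)+\frac{3(W^2-W_0^2)^2}{1-\rho^2}. \]
The bracket vanishes at both endpoints, so $W=W_0$.
\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{thm:profile}(a)]
By Lemma \ref{lem:b} we may apply Lemma \ref{lem:limit} to any sequence $\tau_j\to\infty$, with a fixed $\mu_j=\mu>0$. After undoing the scaling, a subsequence of $Y(\tau_j+\cdot,\cdot)$ converges to a stationary solution on $(-1,\infty)$.

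In particular, $Y$ is bounded on $[\tau_0,\infty)\times I$ for each compact interval $I\subset(-1,\infty)$ that contains $0$. So is $Y_x$, by integration along characteristics from a neighborhood of the cone. For $k\geq2$ the equation
\[ (\partial_\tau+x\partial_x+k-1)\partial_x^kY=\partial_x^{k-1}[h_1(x,Y)] \]
shows inductively that all $\partial_x^kY$ are bounded there. Hence the limits are smooth.

The accumulation points of $b$ form an interval, and each of them determines a different profile in Lemma \ref{lem:ODE}. There are only countably many profiles, so $b$ converges. Consequently, the whole family $\psi^\lambda$ converges to one self--similar solution with a profile $W$. The convergence is locally uniform in $\{u<0,\ r>0\}$, together with all $v$--derivatives. If $W=0$, we are in case (ii).

Next, we bound the energy. We apply \eqref{eq:star} to $\psi^\lambda$ with $R=\frac1{40}$ and a small fixed $\rho$. The last term stays bounded as $\lambda\to0$. Since $m=1$, Lemma \ref{lem:Morawetz} gives
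\begin{equation}\label{eq:log}
\int_{-1}^1E(t;\rho)\,dt\lesssim\rho\,\fe(1)^2+\rho|\log\rho|.
\end{equation}
In terms of $\psi$ this shows $\fe(\lambda/40)^2\leq\frac12\fe(\lambda)^2+C$ for small $\lambda$. Thus $\fe(\lambda)$ is bounded as $\lambda\to0$.

Now let $W\neq0$, so that $W(0)=\pm1$. If $W(0)=-1$, we reflect the solution. Take any $t_0<0$ if $W$ is nonconstant, and $t_0=0$ if $W$ is constant. The limit of $\psi^\lambda$ is then a smooth solution near $(t_0,0)$. We use \eqref{eq:star} and \eqref{eq:log} around this point, and let first $\lambda\to0$ and then $\rho\to0$. For small $R$ this shows that the quantities belonging to $\psi^\lambda$ satisfy
\[ \limsup_{\lambda\to0}\left[\fe_{t_0}(R)+\fn_{t_0}(R)\right]=O(R^2). \]
By Corollary \ref{cor:eps}(a), the functions $r^{-2}\psi^\lambda$ are smooth, and bounded in $C^\infty$, in a fixed neighborhood of $(t_0,0)$.

The original solution vanishes on the axis for $t<0$, so no reflection was made and $W(0)=1$. If $W$ were constant, the origin would not be singular. Hence $W=W^a$ and $W(1)=0$. Finally, the bounds on $u$--derivatives propagate from the axis along outgoing rays. This gives convergence in $C^\infty_\loc$, which is (i).
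\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:profile}(b)]
Now $0\leq w\leq1$ in the cone near its tip. The function $Z=2rw$ satisfies
\begin{equation}\label{eq:Z}
Z_{tt}-Z_{rr}=4Z_{uv}=3(1-w^2)r^{-2}Z\geq0.
\end{equation}
On the axis, $Z_u=-1$ and $Z_v=1$. Hence
\begin{equation}\label{eq:onesided}
Z_u\geq-1,\qquad Z_v\leq1
\end{equation}
near the tip. On the cone $Z_u=\gamma'-\gamma$, so $\gamma'\geq-1$. Furthermore, $\int^\infty\gamma(1-\gamma^2)d\tau<\infty$ by \eqref{eq:b} and Lemma \ref{lem:b}. Each downward crossing of a compact interval in $(0,1)$ contributes a fixed amount to this integral, so there are only finitely many. Thus $\gamma$ converges. By part (a) and Lemma \ref{lem:ODE}, it remains to exclude (ii).

Assume (ii). Then
\[ L(t):=\max\{r\leq|t|:w(t,r)\geq\tfrac12\} \]
is positive and upper semicontinuous, and $L(t)=o(|t|)$. Given $\varepsilon>0$, we choose $t_0<0$ close to $0$ with $L\leq\frac14\varepsilon|t_0|$ on $J=[2t_0,\frac12t_0]$. Let $t_1$ maximize $L(t)-\varepsilon|t-t_0|$ on $J$. The maximum is positive, so $|t_1-t_0|\leq\frac14|t_0|$. Therefore $L(t)\leq2L(t_1)$ whenever $|t-t_1|\leq L(t_1)/\varepsilon$.

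We move $t_1$ to $0$ and rescale $L(t_1)$ to $1$. This gives solutions $w_\varepsilon$ on $Q_{1/\varepsilon}$ with
\[ 0\leq w_\varepsilon\leq1,\qquad w_\varepsilon(0,1)\geq\tfrac12,\qquad w_\varepsilon\leq\tfrac12\mbox{ for }r\geq2. \]
Let $Z_0$ be a local weak--$*$ limit of $Z_\varepsilon=2rw_\varepsilon$ as $\varepsilon\to0$. By \eqref{eq:onesided}, $Z_\varepsilon\geq\frac12$ on a fixed null rectangle with a corner at $(t,r)=(0,1)$. Hence $Z_0\neq0$.

On the other hand, the function $\eta(r)=\sqrt r\sin\log\frac r2$ is nonnegative on $[2,2e^\pi]$, vanishes at the endpoints, and solves $\eta''=-\frac54r^{-2}\eta$. By \eqref{eq:Z}, $I_\varepsilon(t):=\int_2^{2e^\pi}\eta Z_\varepsilon\,dr$ satisfies
\[ I_\varepsilon''\geq\left(\tfrac94-\tfrac54\right)\int_2^{2e^\pi}r^{-2}\eta Z_\varepsilon\,dr\geq\tfrac14e^{-2\pi}I_\varepsilon. \]
Since $0\leq I_\varepsilon\lesssim1$ for $|t|\leq1/\varepsilon$, it follows that $I_\varepsilon\to0$ locally uniformly. Thus $Z_0=0$ in the strip $2<r<2e^\pi$.

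Finally, \eqref{eq:Z} implies $0\leq(\partial_t^2-\partial_r^2)Z_0\leq3r^{-2}Z_0$. So $Z_0$ solves a linear wave equation with a locally bounded potential. Uniqueness for this equation, with $r$ as the evolution variable, gives $Z_0=0$ for all $r>0$. This contradiction excludes (ii).
\end{proof}

\end{document}
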